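# Non-uniqueness and global regularity for three-dimensional Cahn–Hilliard and Abels–Garcke–Grün flows with non-degenerate mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that finite-energy weak solutions of the unforced three-dimensional Cahn–Hilliard equation with a smooth, strictly positive mobility are in general not unique. This happens in every smooth bounded domain, for a set of mobilities that is open and dense in the uniform norm. The same holds for the Abels–Garcke–Grün model, for every initial velocity. Conversely, if the ratio of the largest to the smallest mobility is below $22.95$, the phase field of every weak solution of either model regularizes instantly and globally. In this range Cahn–Hilliard solutions are unique for data with $3/2$ derivatives in $L^2$, and the exponent $3/2$ is sharp.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain, and let
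$$\Psi(s)=\tfrac\theta2\big[(1+s)\log(1+s)+(1-s)\log(1-s)\big]-\tfrac{\theta_0}2s^2,\qquad 0<\theta<\theta_0 .$$
The mobility $b$ belongs to $\mathcal M=\{b\in C^2([-1,1]):b>0\}$, which we equip with the uniform norm. Consider
$$\partial_t\phi+\mathbf u\cdot\nabla\phi=\operatorname{div}(b(\phi)\nabla\mu),\qquad \mu=-\Delta\phi+\Psi'(\phi),\qquad \partial_n\phi=\partial_n\mu=0\ \text{ on }\partial\Omega. \tag{1.1}$$
The Cahn–Hilliard equation **(CH)** is (1.1) with $\mathbf u=0$. The Abels–Garcke–Grün model **(AGG)** couples (1.1) to
$$\partial_t(\rho\mathbf u)+\operatorname{div}\big(\mathbf u\otimes(\rho\mathbf u-\rho' b(\phi)\nabla\mu)\big)-\operatorname{div}(\nu\,\mathbb D\mathbf u)+\nabla P=-\phi\nabla\mu, \tag{1.2}$$
with $\operatorname{div}\mathbf u=0$ and $\mathbf u|_{\partial\Omega}=0$. The density $\rho(\phi)$ and viscosity $\nu(\phi)$ are positive affine functions on $[-1,1]$. Constant density gives model H.

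### Previous results

For constant mobility, Giorgini [11] constructed local strong solutions of (AGG) in three dimensions. Abels, Garcke and Giorgini [3] then proved that the phase field of every weak solution regularizes instantly.

For variable mobility, global weak solutions are due to Barrett and Blowey [4] for (CH) and to Abels, Depner and Garcke [2] for (AGG). Barrett and Blowey also obtained local strong solutions, and uniqueness in a class stronger than the energy class. They left the uniqueness of weak solutions open.

In two dimensions, Conti, Galimberti, Gatti and Giorgini [6] proved uniqueness and regularity of weak solutions of (CH) for every $b\in\mathcal M$. In three dimensions, Grasselli and Poiatti [13] proved convergence to equilibrium. Garcke, Lv and Wu [10] obtained global strong solutions near local energy minimizers, and they record global regularity of weak solutions as open, even for (CH). To my knowledge, no counterexample to uniqueness and no large-data global regularity theorem was known in three dimensions.

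### New results

Let $A$ be the Neumann realization of $-\Delta$, and let $\mathcal H^s$ be the domain of $A^{s/2}$. Thus $\mathcal H^s=H^s$ for $0\le s<3/2$, and $\mathcal H^s=\{f\in H^s:\partial_nf=0\}$ for $3/2<s\le 3$. Weak solutions are defined in Section 2.

**Theorem 1 (non-uniqueness).** *There is an open dense set $\mathcal U\subset\mathcal M$ with the following property. For each $b\in\mathcal U$ there is a datum $\phi_0\in\bigcap_{s<3/2}\mathcal H^s$, compactly supported in $\Omega$, smooth except at one point and with $|\phi_0|\le\frac12$, such that:*

*(a) (CH) has two global weak solutions $\phi^\pm$ with datum $\phi_0$, both satisfying the energy equality.*

*(b) For all densities and viscosities and every $\mathbf u_0\in L^2_\sigma$, (AGG) has two global weak solutions $(\mathbf u^\pm,\phi^\pm)$ with datum $(\mathbf u_0,\phi_0)$, both satisfying the energy inequality.*

*In both cases $|\phi^\pm|\le\frac12$ on an initial time interval, and $\phi^+\not\equiv\phi^-$ on $(0,\tau)$ for every $\tau>0$.*

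In particular, $\mathcal U$ contains polynomials arbitrarily close to $1$ in the uniform norm. So the uniqueness theorem of [6] is false in three dimensions.

**Theorem 2 (global regularity and uniqueness).** *Let $b\in\mathcal M$ satisfy*
$$\frac{\max b}{\min b}<\frac{23+5\sqrt{21}}2=22.956\ldots \tag{1.3}$$

*(a) Every weak solution of (CH) or (AGG) satisfies, for all $\tau>0$,*
$$\mu\in L^\infty(\tau,\infty;H^1),\qquad \phi\in L^\infty(\tau,\infty;W^{2,6}).$$

*(b) Every weak solution of (CH) is strong for positive times: $\partial_t\phi\in L^2(\tau,T;H^1)$ and $\mu\in L^2(\tau,T;H^3)$ for $0<\tau<T<\infty$. Two weak solutions that agree at a positive time agree afterwards.*

*(c) If $\phi_0\in\mathcal H^{3/2}$, the weak solution of (CH) is unique.*

Theorem 2 requires no smallness of the data or of $b'$, and no separation from the pure phases. By Theorem 1, the exponent $3/2$ cannot be lowered.

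I do not know whether (1.3) is necessary. Theorem 1 does not decide uniqueness in $H^1$ for a prescribed mobility such as $2-s^2$. Nothing is claimed about strict separation or about regularity of the velocity.

### Ideas of the proofs

The biharmonic heat flow has no maximum principle. We construct a discretely self-similar solution $U$ that attains its global maximum, very flatly, at space-time points accumulating at $t=0$. We then let the mobility drop slightly just above this maximum. One solution never sees the drop. The other exceeds the threshold near each maximum point, and the resulting extra flux lifts it above the threshold at the next, larger scale.

Seeking non-uniqueness from critical data, with a difference that arrives from infinitely small scales, follows work on the Navier–Stokes equations [5, 14]. Our scale-invariant norms are in the spirit of [15].

Theorem 2 comes from a monotonicity formula for the dissipation, derived from the semiconvexity of the energy and the Kantorovich inequality. Condition (1.3) is of Cordes type [7]. The final stability estimate uses the weighted dual norm of [4, 6].

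## 2. Preliminaries

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$, and $\|\cdot\|_p$ for the $L^p$ norm. For mean-zero $h$ put $\|h\|_*=\|A^{-1/2}h\|$, so that $\|h\|^2\le\|h\|_*\|\nabla h\|$. For $F\in L^2$, define $\operatorname{div}F\in(H^1)'$ by $\langle\operatorname{div}F,f\rangle=-(F,\nabla f)$. The spaces $L^2_\sigma$ and $H^1_\sigma\subset H^1_0$ are the usual solenoidal spaces. We write $f\asymp g$ if $cg\le f\le Cg$ for positive constants $c,C$. The free energy is $E(\phi)=\int_\Omega\frac12|\nabla\phi|^2+\Psi(\phi)$.

Initial data always satisfy $\phi_0\in H^1$ and $|\phi_0|\le1$, with mean in $(-1,1)$. A *weak solution* of (1.1) has $\phi(0)=\phi_0$, $|\phi|<1$ a.e., and on bounded time intervals
$$\phi\in L^\infty H^1\cap L^2\mathcal H^2,\qquad \mu\in L^2H^1,\qquad \partial_t\phi=\operatorname{div}(b(\phi)\nabla\mu-\phi\mathbf u)\ \text{ in }L^2(H^1)'.$$
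For (AGG) one also requires that $\mathbf u\in C_wL^2_\sigma\cap L^2H^1_\sigma$, that $\mathbf u(0)=\mathbf u_0$, and that (1.2) holds against solenoidal test functions. Finally, with $\mathcal E=E(\phi)+\frac12\int\rho|\mathbf u|^2$, one requires
$$\mathcal E(t)+\int_s^t\!\!\int_\Omega\nu|\mathbb D\mathbf u|^2+b(\phi)|\nabla\mu|^2\le\mathcal E(s) \tag{2.1}$$
for $s=0$ and a.e. $s>0$, and all $t\ge s$.

We use three known facts.

**(F1)** Global weak solutions of (CH) and (AGG) exist for all such data [2, 4].

**(F2)** Every weak solution conserves the mean of $\phi$ and has $\phi\in C([0,\infty);H^1)$. The function $E(\phi)$ is locally absolutely continuous, with derivative $\langle\partial_t\phi,\mu\rangle$. This is the chain rule for convex functionals; see [6, §3]. For (CH) it gives the energy equality.

**(F3)** For a.e. $t$, $\|\mu\|_{H^1}+\|\phi\|_{W^{2,6}}\le C(1+\|\nabla\mu\|)$, with $C$ independent of $t$. See [6, §3] for the mean of $\mu$, and [1, Lemma 2] or [12, Theorem A.2] for the elliptic estimate.

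## 3. A biharmonic heat flow with a flat maximum

Let $\gamma$ and $\Gamma$ be the kernels of $\partial_t+\Delta^2$ on $\mathbb R$ and $\mathbb R^3$. Write $x=(x_1,x')$, and fix $k=60$.

**Lemma 3.** *There is a solution of $\zeta_t+\zeta_{xxxx}=0$, with even Schwartz initial datum, such that*
$$1-\zeta(x,t)\asymp\min\{1,\ x^2+(t-1)^k\}\qquad(x\in\mathbb R,\ t\ge0).$$

*Proof.* For $L\ge2$ consider
$$\zeta(x,t)=L^{5/4}\gamma(x,L+t)+\sum_{j=0}^{k-2}a_j\,\partial_t^j\gamma(x,1+t).$$
We have $\gamma(0,t)=\gamma_0t^{-1/4}$ with $\gamma_0>0$. Put $w=1/(1+t)$ and $f_L(w)=(w+(1-w)/L)^{-5/4}$. Let $T_L$ be the Taylor polynomial of $f_L$ of degree $k-2$ at $w=\frac12$. Since $\partial_t^{j+1}\gamma(0,1+t)$ is a nonzero multiple of $w^{5/4+j}$, we can choose the $a_j$, bounded uniformly in $L$, so that
$$\partial_t\zeta(0,t)=-\tfrac{\gamma_0}4\,w^{5/4}\,\big(f_L(w)-T_L(w)\big).$$
As $f_L^{(k-1)}<0$, Taylor's formula shows that this has the sign of $1-t$ and a zero of order exactly $k-1$ at $t=1$. Hence
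$$\zeta(0,1)-\zeta(0,t)\asymp\min\{1,(t-1)^k\}.$$

Next,
$$\gamma(0,1)-\gamma(x,1)=\frac1{2\pi}\int(1-\cos x\xi)e^{-\xi^4}d\xi\ge c\min\{1,x^2\}.$$
The sum over $j$ is even in $x$, and it and its second $x$-derivative are bounded uniformly in $t$ and $L$. So for $t\le L$,
$$\zeta(0,t)-\zeta(x,t)\ge(cL^{1/2}-C)\min\{1,x^2\}.$$
For $t\ge L$ we have $\zeta\le2^{-1/4}\gamma_0L+C$, whereas $\zeta(0,1)\ge\zeta(0,0)\ge\gamma_0L-C$.

Fix $L$ large and divide $\zeta$ by $\zeta(0,1)$. This gives the lower bound. The upper bound follows from the estimate at $x=0$, evenness, and the boundedness of $\zeta$ and $\zeta_{xx}$. ∎

Put $d(x,t)=|x|+t^{1/4}$ and $\omega(x,t)=x_1^2+|x'|^k+(t-1)^k$. For $0<\lambda<\frac12$ put
$$S(x,t)=(\lambda x,\lambda^4t),\qquad \mathcal A=\{(x,t):t\ge0,\ \lambda^{1/2}\le d\le\lambda^{-1/2}\}.$$

**Proposition 4.** *There exist $\lambda$, a point $z_0=(x_0,1)$, a compact neighbourhood $Q\subset\mathcal A\cap\{|t-1|\le\frac12\}$ of $z_0$, and a bounded $U_0\in C^\infty(\mathbb R^3\setminus\{0\})$ such that the following hold for $U(t)=\Gamma(t)*U_0$ and $\omega_0(x,t)=\omega(x-x_0,t)$.*

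1. *$U\circ S=U$, and $|\nabla^jU|\le C_jd^{-j}$ for all $j\geq0$.*
2. *$1-U\asymp\min\{1,\omega_0\}$ on $\mathcal A$. In particular, $U\le1$ everywhere.*
3. *On $Q$, $\partial_1\Delta U\ge c>0$ and $|\nabla'\Delta U|\le C\omega_0^{1/2}$.*
4. *$\partial_1\Gamma(z-\tilde z)\ge c>0$ for $z\in Q$, $\tilde z\in S^nQ$ and $n\ge1$.*

*Proof.* Let $z_*=(0,1)$, let $B$ be the space-time ball of radius $\frac12$ about $z_*$, and define the finite jet
$$\mathcal JW=\big(\partial_1^i\partial_{x'}^\alpha\partial_t^jW(z_*)\big)_{0\le i\le3,\ |\alpha|+j\le k-1}.$$
If $\mathcal JP$ is a multiple of $\mathcal J(x_1^3)$, Taylor's formula gives $|P|\le C\|P\|_{C^{k+1}(B)}\,\omega$ on $B$. This yields a stability principle:

> (S) The property $1-W\asymp\min\{1,\omega\}$ on a given set is preserved on adding such a $P$, provided $P$ is small enough in $C^{k+1}(B)$ and uniformly on that set.

*Step 1: a single maximum.* The function $W_0=\zeta(x_1,t)e^{-|x'|^k}$ satisfies $1-W_0\asymp\min\{1,\omega\}$ for all $x$ and $t\ge0$. For $\ell\ge0$ and Schwartz $f$, let $W^\ell[f]$ solve
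$$W_t+(\partial_1^2+\ell^2\Delta')^2W=0,\qquad W(0)=f.$$
Then $W_0=W^0[f_0]$ with $f_0$ Schwartz. Dominated convergence in Fourier variables shows that $W^\ell[f]\to W^0[f]$ as $\ell\to0$, uniformly on $\mathbb R^3\times[0,\infty)$ with all derivatives. In the same norms, $W^\ell[f]$ depends continuously on $f$, uniformly for $\ell\le1$.

The components of $f\mapsto\mathcal JW^0[f]$ are, up to nonzero constants, the integrals of $\hat f$ against $\xi_1^{i+4j}(\xi')^\alpha e^{-\xi_1^4}$. These monomials are distinct, so the components are linearly independent. Hence $\mathcal JW^0$ maps some finite-dimensional space $\mathcal F\subset C_c^\infty(\mathbb R^3)$ bijectively onto the space of jets. The same is true of $\mathcal JW^\ell$ for small $\ell$, with uniformly bounded inverse.

Take $f\in C_c^\infty$ close to $f_0$, and take $\ell,\sigma>0$ small. There is a small $e\in\mathcal F$ with $\mathcal JW^\ell[f+e]=\mathcal J(W_0+\sigma x_1^3)$. Fix these choices and put
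$$V(x,t)=W^\ell[f+e](x_1,\ell x',t).$$
Then $V(t)=\Gamma(t)*g$ with $g\in C_c^\infty$. By (S),
$$1-V\asymp\min\{1,\omega\},\qquad \mathcal JV=\mathcal J\big(\zeta(x_1,t)+\sigma x_1^3\big). \tag{3.1}$$
Rescale the elements of $\mathcal F$ in the same way. Then $e\mapsto\mathcal J(\Gamma*e)$ is bijective on $\mathcal F$.

*Step 2: translation.* The function $\partial_1\Gamma(\cdot,1)$ is odd, real analytic and not identically zero. So it is positive at points of arbitrarily large modulus. Choose such a point $x_0$ so that the translates by $x_0$ of $g$ and of all elements of $\mathcal F$ vanish near $0$. Translate $g,V,\mathcal F,B$ and $\mathcal J$ accordingly.

*Step 3: summation over scales.* For $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$, the function $V_f=\Gamma*f$ satisfies
$$|\partial_t^i\nabla^jV_f|\le C(1+d)^{-3-4i-j},\qquad |V_f|\le Cd.$$
The first bound holds because $(1+t)^{3/4}V_f((1+t)^{1/4}\,\cdot\,,t)$ is bounded in the Schwartz class. The second holds because $V_f(0,0)=0$.

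Therefore $U[f]=\sum_{n\in\mathbb Z}V_f\circ S^n$ converges and satisfies property 1. It is the biharmonic heat flow of the bounded function $\sum_nf(\lambda^nx)$. The same bounds show that $U[f]-V_f\to0$ as $\lambda\to0$, uniformly on $\mathcal A$ and with all derivatives on $B$.

For small $\lambda$ we can thus solve $\mathcal JU[g+e_\lambda]=\mathcal JV$ with $e_\lambda\in\mathcal F$, and $e_\lambda\to0$ as $\lambda\to0$. By (S), $U=U[g+e_\lambda]$ satisfies property 2 when $\lambda$ is small. Since $\partial_1\Gamma(z_0)>0$, property 4 holds when $\lambda$ and $Q$ are small.

Finally, the jet in (3.1) is that of a function independent of $x'$, and $\zeta$ is even. So $\partial_1\Delta U(z_0)=6\sigma>0$, and all $(x',t)$-derivatives of $\nabla'\Delta U$ of order at most $k-4$ vanish at $z_0$. Since $k-3\ge k/2$, property 3 follows after shrinking $Q$. ∎

## 4. Proof of Theorem 1

Assume without loss of generality that $0\in\Omega$. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near $0$.

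### 4.1. The mobilities and the datum

Fix a smooth $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. For small $\varepsilon>0$ set
$$\eta=\varepsilon^{13/10},\qquad\delta=\varepsilon^{9/4}.$$
As $\varepsilon\to0$,
$$\varepsilon\eta^{1/4}=o(\eta),\qquad\varepsilon^2\eta^{1/4}+\varepsilon\eta=o(\delta),\qquad\delta=o(\varepsilon\delta^{11/20}). \tag{4.1}$$

Let $L_0=1+\sup|U|$, and let $\varepsilon_0$ be the constant of Proposition 6 below. Define $\mathcal U$ as the set of $b\in\mathcal M$ for which there exist $0<\varepsilon\le\varepsilon_0$, $b_*>0$ and $0<\alpha\le1/(2L_0)$ such that $\tilde b(s)=b(\alpha s)/b_*$ satisfies
$$\max_{|s|\le L_0}\Big|\tilde b(s)-1+\varepsilon\beta\Big(\frac{s-1}\delta\Big)\Big|<\varepsilon^3. \tag{4.2}$$

This set is open. It is also dense. Indeed, given $b_0\in\mathcal M$ and a small $\varepsilon$, put $b_*=b_0(0)$. Then
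$$b(s)=b_0(s)-\varepsilon b_*\beta\big((s/\alpha-1)/\delta\big)$$
lies in $\mathcal M$ and satisfies (4.2) once $\alpha$ is small.

For $b\in\mathcal U$ we take $\phi_0=\alpha\chi U_0$. Since $|\nabla^j\phi_0|\le C_j|x|^{-j}$, its dyadic piece at $|x|\approx2^{-n}$ has $\mathcal H^s$ norm $O(2^{-n(3/2-s)})$ for $0\le s\le2$. So $\phi_0$ has the stated properties.

### 4.2. A linear estimate

For $0<T\le1$ define
$$\|F\|_Y=\sup_{0<t\le T}t^{1/4}\|F\|_{L^8(t/2,t;L^2)},\qquad \mathcal KF(t)=\int_0^te^{-(t-s)A^2}\operatorname{div}F(s)\,ds,$$
and let $X=L^2(0,T;\mathcal H^3)\cap H^1(0,T;(H^1)')$. Note that $\|F\|_Y\le C\sup_t t^{3/8}\|F(t)\|$.

**Lemma 5.** *With $C$ independent of $T$, the function $h=\mathcal KF$ satisfies*
$$\|h\|_X+\|\nabla Ah\|_Y+\sup_t\big(\|\nabla h\|+\|h\|_\infty\big)\le C\|F\|_Y.$$

*Proof.* Let $\|F\|_Y=1$. Summing over dyadic intervals gives $\|F\|_{L^2L^2}\le C$ and $\int_0^t\|F\|\le Ct^{5/8}$. The first bound and the energy estimate control $\|h\|_X$.

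The spectral theorem gives $\|A^{j/2}e^{-\tau A^2}\operatorname{div}F\|\le C\tau^{-(j+1)/4}\|F\|$. Split $F$ at time $t/4$. On $(t/2,t]$, the earlier part contributes at most $Ct^{(3-2j)/8}$ to $\|A^{j/2}h\|$, for $j=1,2,3$.

For $j=1,2$, Hölder's inequality gives the same bound for the later part. For $j=3$, maximal $L^8$-regularity of analytic semigroups on Hilbert spaces [8] bounds the later part by $Ct^{-1/4}$ in $L^8(t/2,t;L^2)$. Finally, Agmon's inequality gives $\|h\|_\infty^2\le C\|\nabla h\|\,\|Ah\|\le C$. ∎

### 4.3. Two disjoint invariant sets

For small $\varepsilon$, Proposition 4 shows that
$$G:=\{U\ge1-\eta\}=\bigcup_{n\in\mathbb Z}G_n,\qquad G_n=S^nG_0,\qquad G_0\subset Q\cap\{\omega_0\le C\eta\}.$$
The sets $G_n$ occupy disjoint time intervals, which tend to $0$ as $n\to\infty$. Define two subsets of $L^2(\Omega\times(0,T))$ by the following a.e. inequalities:
$$\mathcal C_-=\{v:|v-\chi U|\le\delta\},$$
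$$\mathcal C_+=\{v:|v-\chi U|\le\eta,\ \text{ and }v\ge\chi U+3\delta\text{ on }G\}.$$
Both are nonempty, bounded, closed and convex.

Given $v\in\mathcal C_\pm$ and a vector field $\mathbf a$, consider the linear problem
$$\partial_tw=\operatorname{div}\big(\tilde b(v)\mathbf q-w\mathbf a\big),\qquad\mathbf q=\nabla Aw+\Psi''(\alpha v)\nabla w,\qquad w(0)=\chi U_0. \tag{4.3}$$
If $w=v$ and $\mathbf a$ is solenoidal, then $\phi(x,t)=\alpha w(x,b_*t)$ solves (1.1) with velocity $b_*\mathbf a(x,b_*t)$, and $|\phi|\le\frac12$.

**Proposition 6.** *There is $\varepsilon_0>0$ such that the following holds whenever $\varepsilon\le\varepsilon_0$, (4.2) holds, $M\ge0$, and $T$ is small depending on $\varepsilon$ and $M$. For $v\in\mathcal C_\pm$ and $\|\mathbf a\|_{L^\infty L^2}\le M$, problem (4.3) has a unique solution $w\in X$. It belongs to the same set $\mathcal C_\pm$ as $v$, and $\|w\|_X\le C$.*

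*Proof.* All constants are independent of $\varepsilon,T,M,v$ and $\mathbf a$. Take $(1+M)T^{3/8}\le\varepsilon^3$. Also take $T$ so small that $G\cap\{t<T\}$ lies over a fixed ball in the interior of $\{\chi=1\}$.

Uniqueness follows by testing the equation for a difference $h$ with $Ah$, and using $\|h\|_\infty\le C\|\nabla h\|^{3/4}\|\nabla Ah\|^{1/4}$ and Gronwall's lemma.

*Step 1: the leading flux.* Set
$$\beta_v=\beta\Big(\frac{v-1}\delta\Big),\qquad F_0=\varepsilon\beta_v\nabla\Delta U,$$
extended by zero outside $\Omega$. If $\beta_v\ne0$, then $\chi U>1-\eta$, so $F_0$ vanishes outside $G$. The time slices of $G_0$ have volume at most $C\eta^{1/2}$. By scaling, $\|F_0(t)\|\le C\varepsilon\eta^{1/4}t^{-3/8}$, and so $\|F_0\|_Y\le C\varepsilon\eta^{1/4}$.

Put $\bar w=e^{-tA^2}(\chi U_0)$ and
$$H(x,t)=\int_0^t\!\!\int_{\mathbb R^3}\nabla\Gamma(x-y,t-s)\cdot F_0(y,s)\,dy\,ds.$$
The functions $\chi U$ and $\chi H$ solve the same Neumann problems as $\bar w$ and $\mathcal KF_0$, up to the sources $[\Delta^2,\chi]U$ and $[\Delta^2,\chi]H$. These sources are supported in $\operatorname{supp}\nabla\chi$, away from $0$ and from the support of $F_0$. They are therefore bounded with all spatial derivatives, and Duhamel's formula gives
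$$\|\bar w-\chi U\|_{H^4}+\|\mathcal KF_0-\chi H\|_{H^4}\le Ct. \tag{4.4}$$

*Step 2: solving the linear problem.* Let
$$\mathcal Lw=(\tilde b(v)-1)\nabla Aw+\tilde b(v)\Psi''(\alpha v)\nabla w-w\mathbf a.$$
Then $w=\bar w+\mathcal KF$ solves (4.3) provided $F=\mathcal L\bar w+\mathcal L\mathcal KF$.

Proposition 4(1) gives $\|\nabla\Delta(\chi U)\|\le Ct^{-3/8}$ and $\|\nabla(\chi U)\|+\|\chi U\|_\infty\le C$. Together with (4.2), (4.4) and Lemma 5, this yields
$$\|\mathcal L\bar w-F_0\|_Y\le C\varepsilon^3,\qquad\|\mathcal L\mathcal K\|_{Y\to Y}\le C\varepsilon.$$
A Neumann series gives a solution $F$ with $\|F\|_Y\le C\varepsilon\eta^{1/4}$ and $\|F-F_0\|_Y\le C\varepsilon^2\eta^{1/4}$. Hence $\|w\|_X\le C$. By (4.1) and (4.4),
$$|w-\chi U|\le\eta,\qquad|w-\chi U-\chi H|\le\delta. \tag{4.5}$$

If $v\in\mathcal C_-$, then $v\le1+\delta$. So $F_0=0$ and $H=0$, and (4.5) gives $w\in\mathcal C_-$.

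*Step 3: invariance of $\mathcal C_+$.* Let $v\in\mathcal C_+$. By (4.5), it suffices to prove that $H\ge4\delta$ on $G\cap\{t<T\}$. We use only three properties of $\beta_v$: it takes values in $[0,1]$, it vanishes off $G$, and it equals $1$ on $\{U\ge1-\delta\}$. These properties and the formula for $H$ are invariant under $S$. So we may assume $(x,t)\in G_0$, in which case only the $G_n$ with $n\ge0$ contribute.

For $(y,s)\in G_n$ with $n\ge1$, Proposition 4(3) and 4(4) give
$$\nabla\Gamma(x-y,t-s)\cdot\nabla\Delta U(y,s)\ge\lambda^{-3n}(c-C\eta^{1/2})>0.$$
By Proposition 4(2), the set $G_1\cap\{U\ge1-\delta\}$ has measure at least $c\delta^{1/2+3/k}=c\delta^{11/20}$. So these $G_n$ contribute at least $c\varepsilon\delta^{11/20}$ in total.

It remains to bound the contribution of $G_0$. Since $\Gamma(\cdot,1)$ is Schwartz and even in its first variable,
$$\int_{\mathbb R^2}|\partial_1\Gamma(\xi,\tau)|\,d\xi'\le C|\xi_1|\tau^{-3/4},\qquad\int_{\mathbb R^2}|\nabla'\Gamma(\xi,\tau)|\,d\xi'\le C\tau^{-1/2}.$$
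For $(y,s)\in G_0$ we have $|x_1-y_1|\le C\eta^{1/2}$ and $|\nabla'\Delta U(y,s)|\le C\eta^{1/2}$. Integrating in $y'$, then in $y_1$, then in $s$, we find that $G_0$ contributes at most $C\varepsilon\eta$ in absolute value.

Thus $H\ge c\varepsilon\delta^{11/20}-C\varepsilon\eta\ge4\delta$, by (4.1). ∎

### 4.4. Proof of Theorem 1(a)

Take $\mathbf a=0$. The map $v\mapsto w$ sends $\mathcal C_\pm$ into itself. Its image is bounded in $X$, hence relatively compact in $L^2$. The map is continuous: if $v_j\to v$ in $L^2$, every weak limit point of $w_j$ in $X$ solves (4.3), and that solution is unique.

Schauder's theorem gives fixed points $w^\pm\in\mathcal C_\pm$. They satisfy $w^+-w^-\ge2\delta$ on $G\cap\{t<T\}$, so they differ on every initial interval. The functions $\phi^\pm(x,t)=\alpha w^\pm(x,b_*t)$ are weak solutions on $[0,T']$, where $T'=T/b_*$. Continue them globally by (F1). The energy equality follows from (F2). ∎

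### 4.5. Proof of Theorem 1(b)

We combine Proposition 6 with a semi-Galerkin scheme, as in [11]. Let $V_n$ be the span of the first $n$ Stokes eigenfunctions, and put $M_0=1+(\max\rho/\min\rho)^{1/2}\|\mathbf u_0\|$.

Take $v\in\mathcal C_\pm$ and $\mathbf v\in L^2(0,T';V_n)$ with $\|\mathbf v(t)\|\le M_0$ a.e. Solve (4.3) with $\mathbf a(t)=\mathbf v(t/b_*)/b_*$. Return to the original time variable, and write $\phi=\alpha w$ and $\mathbf p=\alpha\mathbf q$. Then $\rho=\rho(\phi)$ satisfies
$$\partial_t\rho+\operatorname{div}\mathbf m=0\ \text{ in }(H^1)',\qquad\mathbf m=\rho\mathbf v-\rho'b(\alpha v)\mathbf p.$$
Both $\mathbf p$ and $\mathbf m$ are bounded in $L^2L^2$, independently of $n$.

Let $\mathbf u\in H^1(0,T';V_n)$ start from the projection of $\mathbf u_0$ and solve the linear ODE
$$(\rho\,\partial_t\mathbf u+(\mathbf m\cdot\nabla)\mathbf u,\mathbf z)+(\nu(\phi)\mathbb D\mathbf u,\mathbb D\mathbf z)=-(\phi\mathbf p,\mathbf z)\qquad(\mathbf z\in V_n).$$
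Taking $\mathbf z=\mathbf u$ gives
$$\frac12\frac d{dt}\int\rho|\mathbf u|^2+\int\nu|\mathbb D\mathbf u|^2=-(\phi\mathbf p,\mathbf u). \tag{4.6}$$
Since $\int_0^{T'}\|\mathbf p\|\le C\sqrt{T'}$, we get $\|\mathbf u(t)\|\le M_0$ for $T'$ small, independently of $n$.

The map $(v,\mathbf v)\mapsto(w,\mathbf u)$ has image bounded in $X\times H^1(0,T';V_n)$. It is compact and continuous as in §4.4, so it has a fixed point. Call the resulting fields $(\mathbf u_n,\phi_n)$. At the fixed point $\mathbf p=\nabla\mu_n$, and (4.6) together with (F2) gives (2.1) with equality.

Now let $n\to\infty$ along a subsequence. Then $\phi_n\to\phi$ weakly in $L^2\mathcal H^3$ and strongly in $C([0,T'];L^2)\cap L^2H^2$. Also $\mathbf u_n\rightharpoonup\mathbf u$ in $L^2H^1_\sigma$. For fixed $\mathbf z\in V_j$ and $n\ge j$,
$$\frac d{dt}(\rho_n\mathbf u_n,\mathbf z)=((\mathbf m_n\cdot\nabla)\mathbf z,\mathbf u_n)-(\nu(\phi_n)\mathbb D\mathbf u_n,\mathbb D\mathbf z)-(\phi_n\nabla\mu_n,\mathbf z), \tag{4.7}$$
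and the right side is bounded in $L^2(0,T')$.

Let $\mathbb P$ be the Leray projection. By Arzelà–Ascoli, $\mathbb P(\rho_n\mathbf u_n)\to\mathbb P(\rho\mathbf u)$ in $C_w([0,T'];L^2_\sigma)$, and hence strongly in $L^2(H^1_\sigma)'$. Pairing with $\mathbf u_n$ gives $\iint\rho_n|\mathbf u_n|^2\to\iint\rho|\mathbf u|^2$. So $\mathbf u_n\to\mathbf u$ strongly in $L^2L^2$. Since $\mathbf z\mapsto\mathbb P(\rho(t)\mathbf z)$ is invertible on $L^2_\sigma$, we also get $\mathbf u\in C_wL^2_\sigma$ and $\mathbf u_n(t)\rightharpoonup\mathbf u(t)$ for every $t$.

We can now pass to the limit in (1.1) and (4.7), and in (2.1) by lower semicontinuity. The limits remain in the closed sets $\mathcal C_\pm$, so they differ on every initial interval. Restarting at $T'$ by (F1) preserves (2.1) and gives global solutions. ∎

## 5. Proof of Theorem 2

The auxiliary notation of Sections 3 and 4 is no longer in force. Let $\underline b=\min b$, $\overline b=\max b$, and $M=\|\mathbf u\|_{L^\infty(0,\infty;L^2)}$, so that $M=0$ for (CH). Condition (1.3) is equivalent to
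$$\kappa_0:=\frac{\underline b+\overline b}{2(\underline b\,\overline b)^{1/2}}<\frac52.$$
Fix $0<\varepsilon<\frac1{100}$ such that $\kappa:=\kappa_0\frac{1+\varepsilon}{1-2\varepsilon}<\frac52$, and put $\Lambda=1+M/(\varepsilon\underline b)$. Define
$$D=\underline b\Lambda^2+\int_\Omega b(\phi)|\nabla\mu|^2,\qquad p=(\Lambda^2+\|\nabla\mu\|^2)^{1/2},\qquad q=(\underline b^2\Lambda^2+\|b(\phi)\nabla\mu\|^2)^{1/2}.$$

From $(b-\underline b)(\overline b-b)\ge0$ we get $q^2+\underline b\,\overline b\,p^2\le(\underline b+\overline b)D$. This gives the Kantorovich inequality
$$pq\le\kappa_0D. \tag{5.1}$$
Moreover $p^2\asymp q^2\asymp D$, and by (F3),
$$\|\partial_t\phi\|_*+\|\mu\|_{H^1}+\|\phi\|_{W^{2,6}}\le CD^{1/2}. \tag{5.2}$$

### Step 1. The basic inequality

Fix $t>0$. For $0<r\le t$ put $h=\phi(t-r)-\phi(t)$ and
$$y(r)=\int_{t-r}^tD,\qquad z(r)=\int_{t-r}^tq,\qquad g(r)=\|\nabla h\|.$$
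Since $\Psi''\ge-\theta_0$, for a.e. $r$,
$$E(\phi(t-r))-E(\phi(t))\le(\mu(t-r),h)-\tfrac12g^2+\tfrac{\theta_0}2\|h\|^2.$$
The last term is at most $\frac14g^2+C\|h\|_*^2\le\frac14g^2+C_0ry$. Evaluate the left side by (F2), and $(\mu(t-r),h)$ by the equation. This gives
$$(1-C_0r)y+\tfrac14g^2\le I+e, \tag{5.3}$$
where
$$I(r)=\int_{t-r}^t\Big[\underline b\Lambda^2+\big(b(\phi(s))\nabla\mu(s),\nabla\mu(t-r)\big)\Big]ds,$$
$$e(r)=\int_{t-r}^t\big(\phi(s)\mathbf u(s),\nabla\mu(s)-\nabla\mu(t-r)\big)\,ds.$$
Since $\|\phi\mathbf u\|\le\varepsilon\underline b\Lambda$,
$$|e|\le\varepsilon y+\varepsilon\underline b\Lambda r\,p(t-r). \tag{5.4}$$
Fix $r_0\le1$ with $C_0r_0\le\varepsilon$.

### Step 2. The monotonicity formula

We have $I\le p(t-r)z$ and $\underline b\Lambda r\le z$. So for a.e. $r\le\min\{r_0,t\}$,
$$(1-2\varepsilon)y\le(1+\varepsilon)\,p(t-r)\,z. \tag{5.5}$$
Multiplying by $z'=q(t-r)$ and using (5.1) gives $yz'\le\kappa zy'$. Thus **$y^\kappa/z$ is nondecreasing.**

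Let $R\le\min\{r_0,t\}$. Choose $r_1\in(R/2,R)$ at which (5.5) holds and $D(t-r_1)\le2y(R)/R$. For $r\le R/2$,
$$\frac{y(r)^\kappa}{z(r)}\le\frac{y(r_1)^\kappa}{z(r_1)}\le Cy(R)^{\kappa-1}p(t-r_1)\le Cy(R)^{\kappa-1/2}R^{-1/2}.$$
Since $z(r)\le C(ry(r))^{1/2}$, we conclude that
$$y(r)\le C(r/R)^\sigma y(R)\quad(0<r\le R),\qquad\sigma=\frac1{2\kappa-1}>\frac14. \tag{5.6}$$

### Step 3. Hölder continuity in time

For mean-zero $f\in W^{2,6}$ and $0<\ell\le1$,
$$\|f\|_\infty+\ell\|\nabla f\|_\infty\le C\big(\ell^{-5/2}\|f\|_*+\ell^{3/2}\|f\|_{W^{2,6}}\big). \tag{5.7}$$
To see this, fix $x\in\overline\Omega$ and take a ball in $\Omega$ of radius $c\ell$ within distance $\ell$ of $x$. By Morrey's embedding, $f$ differs on this ball from its first-order Taylor polynomial $P$ at $x$ by at most $C\ell^{3/2}\|f\|_{W^{2,6}}$. The numbers $P(x)$ and $\ell\partial_iP$ are integrals of $P$ against test functions $\psi$ supported in the ball, with $\|\psi\|_1\le C$ and $\|\nabla\psi\|\le C\ell^{-5/2}$. This proves (5.7).

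Let $\phi_J$ be the time average of $\phi$ over an interval $J$ with $|J|\le1$, and let $J'$ be one half of $J$. By (5.2) and (5.7) with $\ell=|J|^{1/4}$,
$$\|\phi_J-\phi_{J'}\|_\infty+|J|^{1/4}\|\nabla(\phi_J-\phi_{J'})\|_\infty\le C|J|^{-1/8}\Big(\int_JD\Big)^{1/2}. \tag{5.8}$$

From now on set
$$R=\min\{r_0,t/2\},\qquad N=N(t)=R^{-1/4}\int_{t-2R}^tD,\qquad\vartheta=\frac\sigma2-\frac18>0.$$
For $J\subset[t-R,t]$, estimate (5.6) at the right endpoint of $J$ bounds the right side of (5.8) by $CN^{1/2}(|J|/R)^\vartheta$. Start from $J=[s,s']$ and halve repeatedly towards each endpoint. The averages converge to $\phi(s)$ and $\phi(s')$ in $L^2$, so
$$\|\phi(s)-\phi(s')\|_\infty\le CN^{1/2}(|s-s'|/R)^\vartheta\qquad(s,s'\in[t-R,t]). \tag{5.9}$$

### Step 4. Part (a) for (CH)

By (5.9), for $r\le R$ and $s\in[t-r,t]$,
$$b(\phi(s))\le K(r)\,b(\phi(t-r)),\qquad K(r)=\exp\big(CN^{1/2}(r/R)^\vartheta\big).$$
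The Cauchy–Schwarz inequality with weight $b(\phi(s))$ now gives a better bound for $I$:
$$I\le(Kryy')^{1/2}. \tag{5.10}$$

For (CH) we have $e=0$, so (5.3) yields $(1-C_0r)^2y\le Kry'$. Hence
$$\Big(\log\frac yr\Big)'\ge-2C_0-\frac{\log K(r)}r.$$
The right side is integrable at $0$. At every Lebesgue point $t$ of $D$ we obtain
$$D(t)\le Ce^{C\sqrt N}\,NR^{-3/4}. \tag{5.11}$$
For $t\ge\tau$, $R$ is bounded below and $N$ is bounded above. With (5.2), this proves (a) for (CH).

### Step 5. Part (a) for (AGG)

Let $t\ge\tau$. Constants may now depend on $\tau$ and the initial energy, but not on $t$. By (2.1), $N$ is bounded, so $K\le1+Cr^\vartheta$.

We first bound $\nabla\phi$. Since $\underline b\Lambda r\,p(t-r)\le(ryy')^{1/2}$, inequalities (5.3), (5.4) and (5.10) give
$$(1-2\varepsilon)y\le(K^{1/2}+\varepsilon)(ryy')^{1/2}.$$
Thus $ry'\ge\frac78y$ for small $r$, and so $y(r)\le Cr^{7/8}$. Summing (5.8) over $J=[t-2^{-n}R,t]$ gives $\|\nabla\phi(t)\|_\infty\le C$. As $\tau$ is arbitrary, this bound holds for all $t\ge\tau/2$.

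Next we improve (5.4). For $\mathbf v\in H^1_\sigma$ we have the identity $(\phi\nabla\mu,\mathbf v)=-(\nabla\phi\otimes\nabla\phi,\nabla\mathbf v)$. With $s'=t-r$, the integrand of $e$ equals
$$\big(\phi(s)\nabla\mu(s)-\phi(s')\nabla\mu(s'),\mathbf u(s)\big)+\big((\phi(s')-\phi(s))\nabla\mu(s'),\mathbf u(s)\big).$$
Put $m(\xi)=\|\nabla\mathbf u(t-\xi)\|$. Apply the identity to the first term, and (5.9) and $p\le CD$ to the second. We get
$$|e|\le Ce_1+Cr^{1+\vartheta}y',\qquad e_1(r)=\int_0^rm(\xi)\big(g(\xi)+g(r)\big)\,d\xi.$$

Insert this and $I\le\frac12y+\frac12Kry'$ into (5.3):
$$\Big(\frac yr\Big)'+Cr^{\vartheta-1}\frac yr\ge c\frac{g^2}{r^2}-C\frac{e_1}{r^2}.$$
The integrating factor is bounded above and below. Integrating over $(r_1,R)$ and using Fubini's theorem gives
$$\frac{y(r_1)}{r_1}+c\int_{r_1}^R\frac{g^2}{r^2}\,dr\le C+C\int_{r_1}^R\frac gr\Big(m(r)+\frac1r\int_0^rm\Big)dr+\frac C{r_1}\int_0^{r_1}mg.$$

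By the inequalities of Young and Hardy, the middle term on the right is at most $c\int_{r_1}^Rg^2/r^2+C\|\nabla\mathbf u\|^2_{L^2L^2}$. By (F2), $g(\xi)\to0$ as $\xi\to0$. So the last term tends to $0$ with $r_1$ whenever $t$ is a Lebesgue point of $\|\nabla\mathbf u\|$. Hence $D(t)\le C$ for a.e. $t\ge\tau$, which proves (a).

### Step 6. Stability, and part (b)

Let $\phi_1,\phi_2$ be weak solutions of (CH) with the same mean, and let $D_1,D_2$ be the corresponding functions $D$. Put $h=\phi_1-\phi_2$. Let $w$ be the mean-zero solution of
$$-\operatorname{div}(b(\phi_1)\nabla w)=h,\qquad\partial_nw=0,$$
and put $Q=(h,w)\asymp\|\nabla w\|^2\asymp\|h\|_*^2$. We claim that, a.e. on $(0,\infty)$,
$$Q'+\tfrac12\|\nabla h\|^2\le C(D_1+D_2)^{4/3}Q. \tag{5.12}$$

By (a), for positive times the $\phi_i$ are locally Lipschitz in $(H^1)'$ and continuous in $C^1(\overline\Omega)$. Hence $w$ is continuous in $W^{2,6}$. The identity
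$$Q(t)-Q(s)=\big(h(t)-h(s),w(t)+w(s)\big)-\int_\Omega\big[b(\phi_1(t))-b(\phi_1(s))\big]\nabla w(t)\cdot\nabla w(s)$$
and the assumption $b\in C^2$ then show that $Q$ is locally Lipschitz, with
$$Q'=-2(\mu_1-\mu_2,h)-2\big((b(\phi_1)-b(\phi_2))\nabla\mu_2,\nabla w\big)-\big\langle\partial_t\phi_1,b'(\phi_1)|\nabla w|^2\big\rangle. \tag{5.13}$$
Since $\Psi''\ge-\theta_0$, the first term is at most $-\|\nabla h\|^2+CQ$.

Set $L=(D_1+D_2)^{1/3}$, $n=\|\nabla w\|$ and $Z=\|\nabla h\|+L^2n$. Interpolating between $L^\infty$ and $W^{2,6}$ gives $\|\nabla\phi_1\|_\infty\le CL$. Elliptic estimates for
$$-b(\phi_1)\Delta w=h+b'(\phi_1)\nabla\phi_1\cdot\nabla w$$
and interpolation then give, successively,
$$\|\nabla w\|_6\le C(nZ)^{1/2},\qquad\|\nabla w\|_3\le Cn^{3/4}Z^{1/4},\qquad\|\nabla^2w\|_6+L\|\nabla w\|_6\le CZ.$$
So the last two terms of (5.13) are bounded by
$$CL^{3/2}\big(\|h\|_6+\|\nabla^2w\|_6+L\|\nabla w\|_6\big)\|\nabla w\|_3\le CL^{3/2}n^{3/4}Z^{5/4}\le\tfrac14Z^2+CL^4n^2.$$
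This proves (5.12).

Uniqueness from positive times follows from (5.12), part (a) and Gronwall's lemma. Next take $\phi_2=\phi_1(\cdot+s)$. Then $Q(\tau)\le Cs^2$ by (a), and (5.12) gives $\partial_t\phi\in L^2(\tau,T;H^1)$. Finally, apply elliptic regularity twice to
$$b(\phi)\Delta\mu=\partial_t\phi-b'(\phi)\nabla\phi\cdot\nabla\mu.$$
Since $\phi\in L^\infty(\tau,T;W^{2,6})$, this gives first $\mu\in L^2(\tau,T;H^2)$ and then $\mu\in L^2(\tau,T;H^3)$. This proves (b).

### Step 7. Part (c)

By (5.12), it suffices to show that $D^{4/3}$ is integrable near $t=0$ for every weak solution with datum $\phi_0\in\mathcal H^{3/2}$.

Let $\lambda_j$ be the eigenvalues of $A$, and $c_j$ the coefficients of $\phi_0$ in an orthonormal eigenbasis. Put
$$\Theta(t)=\sum_j\lambda_j\min\{1,t\lambda_j^2\}\,c_j^2.$$
Since $\sum_j\lambda_j^{3/2}c_j^2<\infty$,
$$\sup_{t>0}t^{-1/4}\Theta(t)+\int_0^\infty t^{-1/4}\Theta(t)\,\frac{dt}t<\infty. \tag{5.14}$$

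For $t\le r_0$ let $Y=\int_0^tD$ and $h=\phi(t)-\phi_0$, so that $\|h\|_*^2\le CtY$. The function $\Psi$ is Hölder continuous of order $4/5$ on $[-1,1]$. The energy equality therefore gives
$$Y+\tfrac12\|\nabla h\|^2\le Ct+|(\nabla\phi_0,\nabla h)|+C\|h\|^{4/5}.$$
Splitting the spectrum at $\lambda_j=t^{-1/2}$,
$$|(\nabla\phi_0,\nabla h)|\le\Theta(t)^{1/2}\big(t^{-1/2}\|h\|_*+\|\nabla h\|\big).$$
Also $\|h\|^{4/5}\le C(tY\|\nabla h\|^2)^{1/5}$. Young's inequality yields $Y\le C(\Theta(t)+t^{1/3})$.

For these $t$ we have $N(t)=(t/2)^{-1/4}Y$. By (5.14), $N$ is bounded and $\int_0^{r_0}N(t)\,dt/t<\infty$. Now (5.11) gives
$$D(t)^{4/3}\le C\,\frac{N(t)}t\in L^1(0,r_0).$$
For two solutions with the same datum, $Q(t)\to0$ as $t\to0$. Gronwall's lemma in (5.12) then gives $Q\equiv0$. ∎

## References

[1] H. Abels, On a diffuse interface model for two-phase flows of viscous, incompressible fluids with matched densities, *Arch. Ration. Mech. Anal.* 194 (2009).

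[2] H. Abels, D. Depner, H. Garcke, Existence of weak solutions for a diffuse interface model for two-phase flows of incompressible fluids with different densities, *J. Math. Fluid Mech.* 15 (2013).

[3] H. Abels, H. Garcke, A. Giorgini, Global regularity and asymptotic stabilization for the incompressible Navier–Stokes–Cahn–Hilliard model with unmatched densities, *Math. Ann.* 389 (2024).

[4] J. W. Barrett, J. F. Blowey, Finite element approximation of the Cahn–Hilliard equation with concentration dependent mobility, *Math. Comp.* 68 (1999). The existence proof follows [9].

[5] M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data, *Invent. Math.*

[6] M. Conti, P. Galimberti, S. Gatti, A. Giorgini, New results for the Cahn–Hilliard equation with non-degenerate mobility: well-posedness and longtime behavior, *Calc. Var. PDE* 64 (2025), no. 87.

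[7] H. O. Cordes, Über die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen, *Math. Ann.* 131 (1956).

[8] L. de Simon, Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine, *Rend. Sem. Mat. Univ. Padova* 34 (1964).

[9] C. M. Elliott, H. Garcke, On the Cahn–Hilliard equation with degenerate mobility, *SIAM J. Math. Anal.* 27 (1996).

[10] H. Garcke, M. Lv, H. Wu, On a thermodynamically consistent diffuse interface model for incompressible two-phase flows with unmatched densities: energy equality and Lyapunov stability, arXiv:2603.26020.

[11] A. Giorgini, Existence and stability of strong solutions to the Abels–Garcke–Grün model in three dimensions, *Interfaces Free Bound.* 24 (2022), 565–608.

[12] A. Giorgini, A. Miranville, R. Temam, Uniqueness and regularity for the Navier–Stokes–Cahn–Hilliard system, *SIAM J. Math. Anal.* 51 (2019).

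[13] M. Grasselli, A. Poiatti, Convergence to equilibrium of weak solutions to the Cahn–Hilliard equation with non-degenerate mobility and singular potential, arXiv:2510.17296.

[14] H. Jia, V. Šverák, Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?, *J. Funct. Anal.* 268 (2015).

[15] H. Koch, T. Lamm, Parabolic equations with rough data, arXiv:1310.3658.
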